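\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title[Collapsing of Long-Time Solutions to the Chern-Ricci Flow]{Local Estimates and Collapsing of Long-Time Solutions to the Chern-Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the normalized Chern-Ricci flow on a compact complex manifold with semi-ample canonical line bundle and intermediate Kodaira dimension. We prove that, in every dimension and for every initial Hermitian metric, the flow converges to a twisted K\"ahler-Einstein current on the canonical model, and that the convergence is smooth on an open set of full measure. This set contains all regular fibers when the base or the fiber is a curve, when there are no singular fibers, or when the initial metric satisfies a $\partial\bar\partial$-closedness condition along the fibers. In particular, on threefolds the flow always converges smoothly away from the singular fibers.
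\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact connected complex manifold of dimension $n$, not necessarily K\"ahler. This paper concerns the normalized Chern-Ricci flow
\begin{equation}\label{crf}
\partial_t\omega=-Ric(\omega)-\omega,\qquad \omega(0)=\omega_0,
\end{equation}
where $\omega_0$ is an arbitrary Hermitian metric and $Ric(\omega)=-\ddb\log\omega^n$. The flow was introduced by Gill \cite{G1} and Tosatti-Weinkove \cite{TW15}. It is the K\"ahler-Ricci flow when $\omega_0$ is K\"ahler.

We assume that $K_X$ is semi-ample, so the solution exists for all time \cite{TW15}. For Kodaira dimension $0$ or $n$, its convergence was studied by Gill \cite{G1,G2}, and Gromov-Hausdorff limits in the latter case were recently studied by Sun \cite{Su1,Su2}. We treat the remaining range $0<m:=kod(X)<n$, in which the flow collapses. Put $k=n-m$, and let
\begin{equation}\label{fib}
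f:X\to Y=X_{can}\subset\mathbb{CP}^N
\end{equation}
be the fibration with connected fibers given by a suitable system $|\ell K_X|$. Let $V\subset Y$ consist of the singular points of $Y$ and the critical values of $f$. We write $Y^\circ=Y\setminus V$, $X^\circ=f^{-1}(Y^\circ)$ and $X_y=f^{-1}(y)$. Set $\chi=\ell^{-1}\omega_{FS}|_Y$, and fix a smooth volume form $\Omega$ with $\ddb\log\Omega=f^*\chi$. We usually omit $f^*$. With $\ve=e^{-t}$, the flow is equivalent to
\begin{equation}\label{ma}
\partial_t\varphi=\log\frac{\omega^n}{\ve^k\Omega}-\varphi,\qquad
\omega=(1-\ve)\chi+\ve\omega_0+\ddb\varphi,\qquad\varphi(0)=0.
\end{equation}

The K\"ahler case is well understood. Song-Tian \cite{ST07,ST12,ST16} proved convergence to a twisted K\"ahler-Einstein metric $\omega_{can}$ on $Y$. After local estimates by Fong-Z.~Zhang \cite{FZ15}, Tosatti-Weinkove-Yang \cite{TWY18}, Fong-Y.~Zhang \cite{FZ20} and others, Hein-Lee-Tosatti \cite{HLT} showed that the convergence is smooth on $X^\circ$. The Gromov-Hausdorff limit was identified by Lee-Tosatti-J.~Zhang \cite{LTZ}.

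Much less is available for Hermitian metrics. The closest published work that we know is by Tosatti-Weinkove-Yang \cite{TWY15}, who proved $C^\alpha$ convergence for Gauduchon metrics on elliptic bundles over curves of genus at least two. See also \cite{AT} for smooth convergence from a special class of initial metrics on non-K\"ahler elliptic surfaces. The local estimates in the K\"ahler case start from the parabolic Schwarz lemma $tr_\omega\chi\le C$, and the proof of that lemma breaks down in the presence of torsion. This leaves the following problem.

\begin{ques}\label{mainq}
Let $\omega_0$ be any Hermitian metric on $X$.
\begin{itemize}
\item[(1)] Does the flow \eqref{crf} converge to a twisted K\"ahler-Einstein metric on $X_{can}$?
\item[(2)] Is the convergence smooth away from the singular fibers?
\end{itemize}
\end{ques}

We first describe the limit. On a regular fiber $X_y$, the quotient $\Omega/\chi^m$ is a volume form with zero Ricci form. By the Hermitian Calabi-Yau theorem \cite{TW10}, there is a unique $\rho_y$ with $\int_{X_y}\rho_y\omega_0^k=0$ such that $\omega_0|_{X_y}+\ddb\rho_y$ is a Hermitian metric whose volume form is a constant multiple of $\Omega/\chi^m$. By the implicit function theorem, the $\rho_y$ form a smooth function $\rho$ on $X^\circ$. Put
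\[
\omega_{SF}=\omega_0+\ddb\rho,\qquad b(y)=\int_{X_y}\omega_{SF}^k,\qquad
\mu=\frac{f_*\Omega}{\binom nm b}.
\]
Then $\mu$ is a smooth volume form on $Y^\circ$ and $\binom nm\mu\wedge\omega_{SF}^k=\Omega$. The limit equation is
\begin{equation}\label{limit}
\omega_\infty^m=e^u\mu,\qquad\omega_\infty=\chi+\ddb u\ge0\quad\text{on }Y^\circ.
\end{equation}
Where $u$ is smooth, it gives $Ric(\omega_\infty)=-\omega_\infty+\omega_{WP}+\ddb\log b$. Here $\omega_{WP}=\chi-\ddb\log f_*\Omega$ is the Weil-Petersson form.

Our first result answers Question \ref{mainq}(1).

\begin{thm}\label{thm.weak}
Let $f$ be as in \eqref{fib} and let $\omega_0$ be any Hermitian metric.
\begin{itemize}
\item[(i)] We have $|\varphi|+|\partial_t\varphi|\le C$ on $X\times[0,\infty)$. In particular, $e^{kt}\omega(t)^n$ is uniformly equivalent to $\Omega$.
\item[(ii)] Equation \eqref{limit} has a unique bounded continuous solution $u$, and $\varphi(t)\to f^*u$ locally uniformly on $X^\circ$. Hence $\omega(t)\to f^*\omega_\infty$ as currents on $X$.
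\end{itemize}
\end{thm}

Let $Y'\subset Y^\circ$ be the largest open set on which $u$ is smooth. On $Y'$ the form $\omega_\infty$ is a K\"ahler metric.

\begin{thm}\label{thm.smooth}
In the same setting, the following hold on compact subsets of $f^{-1}(Y')$ as $t\to\infty$.
\begin{itemize}
\item[(i)] $\omega(t)\to f^*\omega_\infty$ in $C^\infty$, and $|\omega(t)-f^*\omega_\infty-e^{-t}\omega_{SF}|_{\omega(t)}\to0$.
\item[(ii)] $e^t\omega(t)|_{X_y}$ converges in $C^\infty$ to the Chern-Ricci flat metric $\omega_{SF}|_{X_y}$.
\item[(iii)] $|Ric(\omega(t))+f^*\omega_\infty|_{\omega(t)}\to0$. In particular, the Chern scalar curvature tends to $-m$.
\end{itemize}
\end{thm}

\begin{thm}\label{thm.reg}
The set $Y^\circ\setminus Y'$ always has measure zero. It is empty in each of the following cases:
\begin{itemize}
\item[(a)] $m=1$;
\item[(b)] $V=\emptyset$;
\item[(c)] $\partial\bar\partial\omega_0$ and $\partial\bar\partial\omega_0^2$ restrict to zero on every regular fiber. This is automatic if $m=n-1$.
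\end{itemize}
\end{thm}

Together, these theorems settle Question \ref{mainq} for threefolds.

\begin{cor}\label{cor}
Suppose that $n=3$ and $\omega_0$ is any Hermitian metric, or that $n=4$ and $\omega_0$ is pluriclosed. Then the conclusions of Theorem \ref{thm.smooth} hold on all of $X^\circ$.
\end{cor}

\begin{rem}
We do not prove that $Y'=Y^\circ$ when $2\le m\le n-2$, singular fibers are present and (c) fails. In that case our answer to Question \ref{mainq}(2) holds only off a closed set of measure zero. By Theorem \ref{thm.smooth}, what remains is the regularity of solutions to the elliptic equation \eqref{limit}.
\end{rem}

\begin{rem}
If $b$ is constant, then \eqref{limit} is the equation of Song-Tian and $\omega_\infty=\omega_{can}$. This is so when $\omega_0$ is K\"ahler, and we then recover the smooth convergence of \cite{HLT} by a different method. In general the limit depends on the initial metric. Replacing $\omega_0$ by $e^{f^*a}\omega_0$ multiplies $b$ by $e^{ka}$. Thus, when $V=\emptyset$, every K\"ahler metric in $[\chi]$ is the limit of some solution of \eqref{crf}.
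\end{rem}

Parts of our argument resemble the method of Fong-Y.~Zhang \cite{FZ20}. They localize the maximum principle around a whole fiber by functions pulled back from the base, whose Laplacians stay bounded during the collapse, and they compare two solutions through the difference of their potentials. Their bound on the Laplacians comes from the Schwarz lemma. We use pulled-back functions as barriers instead. At a point where a barrier touches the solution, we need the bound only for a reference metric, and there it is automatic.

Several ideas are borrowed. Gluing local subsolutions on a Hermitian manifold is in the spirit of Guedj-Lu \cite{GL}. Section \ref{sect:weak} uses the perturbed test functions of Evans \cite{Ev}. Section \ref{sect:C2} combines Savin's small perturbation method \cite{Sa} with the compactness method of Avellaneda-Lin \cite{AL}; Savin's method was applied to collapsing Calabi-Yau metrics by Li-Tosatti \cite{LT}. The passage from almost everywhere differentiability to partial regularity follows the scheme of \cite{ASS}.

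The paper is organized as follows. Section \ref{sect:C0} contains the uniform estimates, and Section \ref{sect:weak} proves Theorem \ref{thm.weak}. Sections \ref{sect:C2} and \ref{sect:Ck} give local second-order and higher-order estimates near fibers, and prove Theorem \ref{thm.smooth}. Section \ref{sect:reg} proves Theorem \ref{thm.reg} and Corollary \ref{cor}.

\section{Cut-off functions and uniform estimates}\label{sect:C0}

Constants $C,c>0$ are independent of $t$ and $\ve$. Every proper subvariety $V'\subset Y$ has a \emph{pole function}. By this we mean a smooth $\psi\le0$ on $Y\setminus V'$ which tends to $-\infty$ along $V'$ and satisfies $\chi+\ddb\psi\ge\chi/2$. Indeed, if homogeneous polynomials $p_i$ of degree $d$ cut out $V'$, take $\psi=(2d\ell)^{-1}\log(\sum|p_i(\xi)|^2/|\xi|^{2d})-C$.

Since $X$ need not be K\"ahler, we transplant subsolutions from a K\"ahler model. Let $Z=\mathbb{CP}^m\times\mathbb{CP}^k$, with Fubini-Study forms $\vartheta_1,\vartheta_2$ and invariant probability measure $d\nu$. Put $\vartheta=\vartheta_1+\ve\vartheta_2$ for $\ve\in(0,1]$. We use the following estimate from \cite{EGZ08,DP}. For $p>1$,
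\begin{equation}\label{egz}
(\vartheta+\ddb v)^n=\Big(\int_Z\vartheta^n\Big)F\,d\nu,\quad\|F\|_{L^p}\le A
\quad\Longrightarrow\quad\osc v\le C(p,A),
\end{equation}
for all $\vartheta$-plurisubharmonic solutions $v$, independently of $\ve$.

For such a function $v$, let $\bar v$ be its average over $\mathbb{CP}^k$. Then $\vartheta_1+\ddb\bar v\ge0$. On each copy of $\mathbb{CP}^k$, the function $(v-\bar v)/\ve$ is $\vartheta_2$-plurisubharmonic with mean zero. Hence there are constants $C_0$ and $C_q$ such that
\[
w[v]:=C_0+\frac{\bar v-v}{\ve}\ge1,\qquad\|w[v]\|_{L^q}\le C_q\quad\text{for all }q<\infty.
\]

\begin{lem}\label{model}
Let $h\ge1$ be smooth on $Z$, with $\|h\|_{L^p}\le A$ for some $p>1$. Then there is a smooth $\vartheta$-plurisubharmonic $v$ such that
\[
|v|\le C,\qquad(\vartheta+\ddb v)^n\ge c\,\ve^kw[v]^{2n}h\,d\nu,
\]
where $C$ and $c$ depend only on $n,p,A$.
\end{lem}

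\begin{proof}
Choose $q$ with $1/p':=2n/q+1/p<1$, and let $\mathcal K=\{w\in C^0(Z):w\ge1,\ \|w\|_{L^q}\le C_q\}$. For $w\in\mathcal K$, let $w_\eta\in\mathcal K$ be its mollification at scale $\eta$ by the unitary group of $Z$. By Yau's theorem \cite{Y}, we can solve the equation in \eqref{egz} with $\sup v=0$ and
\[
F=w_\eta^{2n}h\Big/\int_Zw_\eta^{2n}h\,d\nu.
\]
The denominator lies between $1$ and $C$, and $\|F\|_{L^{p'}}\le C$. So $|v|\le C$.

For fixed $\ve$, Ko\l odziej's estimate \cite{K08} bounds $v$ in a H\"older norm, independently of $w$ and $\eta$. By Schauder's theorem, the continuous map $w\mapsto w[v]$ of $\mathcal K$ to itself has a fixed point. For small $\eta$, the H\"older bound gives $|w_\eta-w|\le1/2$ at the fixed point. Hence $w_\eta\ge w[v]/2$.
\end{proof}

Fix a finite linear projection $\pi:Y\to\mathbb{CP}^m$ and put $g=\pi\circ f$. Then $g^*\vartheta_1\le C\chi$. Let $V'\supset V$ be a proper subvariety of $Y$ such that $g$ is a submersion off $f^{-1}(V')$.

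\begin{lem}\label{subsol}
For each $\ve\in(0,1]$ and each compact $K\subset X\setminus f^{-1}(V')$, there is $\Psi\in C^\infty(X)$ such that
\[
|\Psi|\le C,\quad\chi+\ve\omega_0+\ddb\Psi\ge0\ \text{ on }X,\qquad
(\chi+\ve\omega_0+\ddb\Psi)^n\ge c\,\ve^k\Omega\ \text{ on }K.
\]
The constants are independent of $\ve$ and $K$.
\end{lem}

\begin{proof}
Cover $X$ by finitely many balls $B'\subset\subset B$, with $B$ a coordinate ball. For each set $I$ of $k$ coordinates on $B$, consider
\[
G=(g,z_I):B\to Z,\qquad J=G^*d\nu/\Omega.
\]
Discard the pairs $(B,I)$ for which $J\equiv0$. For the others, $J$ is locally a positive multiple of the squared modulus of a nonzero holomorphic function. So $\int_{B'}J^{1-p}\Omega<\infty$ for some $p>1$. By compactness, there is $\kappa>0$ such that the finitely many sets $K_{B,I}=\overline{B'}\cap\{J\ge\kappa\}$ cover $K$.

Fix $(B,I)$. Let $h_0(\xi)$ be the maximum of $1/J$ on $K_{B,I}\cap G^{-1}(\xi)$, or zero if this set is empty. The function $h_0$ is bounded and upper semicontinuous. By the area formula, $\int h_0^p\,d\nu\le\int_{B'}J^{1-p}\Omega$. We can therefore choose a smooth $h\ge\max(h_0,1)$ whose $L^p$ norm is bounded independently of $K$.

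Let $v$ be given by Lemma \ref{model}, and put $W=w[v]\circ G$. Choose a cut-off function $0\le\zeta\le1$, supported in $B$ and equal to $1$ on $\overline{B'}$. Define on all of $X$
\[
\Psi_{B,I}=\bar v\circ g+\ve\,\frac{\zeta^2}{W}.
\]
This function is uniformly bounded. The term $2\zeta^2W^{-3}\sqrt{-1}\partial W\wedge\bar\partial W$ in $\ddb(\zeta^2/W)$ absorbs the cross terms by the Cauchy-Schwarz inequality. Hence
\[
\ddb(\zeta^2/W)\ge-s\,\ddb W-C\omega_0,\qquad s:=\zeta^2W^{-2}\in[0,1].
\]
Since $-\ve\ddb W=G^*\ddb(v-\bar v)$, we obtain
\[
g^*\vartheta_1+\ddb\Psi_{B,I}\ge(1-s)\,g^*(\vartheta_1+\ddb\bar v)+s\,G^*(\vartheta+\ddb v)-C\ve\omega_0.
\]
Thus $C_1(\chi+\ve\omega_0)+\ddb\Psi_{B,I}\ge s\,G^*(\vartheta+\ddb v)\ge0$. On $K_{B,I}$, the $n$-th power of this form is at least
\[
W^{-2n}\cdot c\,\ve^kW^{2n}(h\circ G)J\,\Omega\ge c\,\ve^k\Omega.
\]
Take $\Psi$ to be the average of the functions $\Psi_{B,I}/C_1$.
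\end{proof}

\begin{prop}\label{C0}
On $X\times[0,\infty)$ we have $|\varphi|+|\partial_t\varphi|\le C$ and $\partial_t^2\varphi\le C$.
\end{prop}

\begin{proof}
Since $\chi^{m+1}=0$, we have $((1-\ve)\chi+\ve\omega_0)^n\le C\ve^k\Omega$. The maximum principle in \eqref{ma} gives $\varphi\le C$.

For the lower bound, fix $T>1$, $\delta\in(0,1/2)$ and a pole function $\psi$ for $V'$. Let $\Psi$ be given by Lemma \ref{subsol} with parameter $e^{-T}$, and consider
\[
Q=\varphi-\tfrac14\Psi-\delta\psi+k(T-t),\qquad 1\le t\le T.
\]
The bound for $\Psi$ does not depend on $K$. So we may choose $K$ in advance, depending on $T$ and $\delta$, to contain all minimum points of $Q$. At $t=1$ we have $Q\ge-C$. At a minimum with $t>1$ we have $\partial_t\varphi\le k$. Also, since $1-e^{-t}\ge1/2$,
\[
\omega\ge\tfrac14(\chi+e^{-T}\omega_0+\ddb\Psi)
\]
at that point. Hence $\partial_t\varphi+\varphi\ge-C-k(T-t)$ there, and so $Q\ge-C$. Taking $t=T$ and letting $\delta\to0$ gives $\varphi\ge-C$.

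The Chern scalar curvature satisfies $(\partial_t-\Delta_\omega)R=|Ric|^2+R$, so $R\ge-C$. The function $a=\partial_t\varphi+\varphi$ therefore satisfies $\partial_ta=-R-m\le C$. Its integrals over unit time intervals are bounded, because $\varphi$ is. Integrating over $[t-1,t]$ and $[t,t+1]$ gives $|a|\le C$. The remaining claims follow.
\end{proof}

\section{Convergence of potentials and proof of Theorem \ref{thm.weak}}\label{sect:weak}

The reason for using functions from the base is the following identity. If $\alpha$ ranges over a bounded set of real $(1,1)$-forms on a compact subset of $Y^\circ$, then
\begin{equation}\label{base}
\ve^{-k}\big(\alpha+\ve(\omega_{SF}-\chi)\big)^n=\binom nm\alpha^m\wedge\omega_{SF}^k+O(\ve)
=\frac{\alpha^m}{\mu}\,\Omega+O(\ve).
\end{equation}
The same corrector $\ve\rho$ thus works for every $\alpha$.

We use viscosity solutions as in \cite{EGZ11}. Write $\chi_q=\chi+\ddb q$. An upper semicontinuous $u$ is a subsolution of \eqref{limit} if $\chi_q\ge0$ and $\chi_q^m\ge e^u\mu$ wherever a smooth $q$ touches $u$ from above. A lower semicontinuous $u$ is a supersolution if $\chi_q^m\le e^u\mu$ wherever a smooth $q$ with $\chi_q>0$ touches $u$ from below.

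We quote two facts from \cite{EGZ11}. Continuous viscosity solutions are the same as continuous solutions in the sense of Bedford-Taylor. On a coordinate ball, a bounded subsolution which lies below a bounded supersolution on the boundary lies below it everywhere.

\begin{lem}\label{comparison}
If $u_1$ is a bounded subsolution and $u_2$ is a bounded supersolution of \eqref{limit} on $Y^\circ$, then $u_1\le u_2$.
\end{lem}

\begin{proof}
Let $\psi$ be a pole function for $V$, with $\psi=0$ if $V=\emptyset$. Put $v=(1-\delta)u_1+\delta\psi$ for small $\delta>0$. Then $v-u_2$ attains its maximum $S$ at some $y_0\in Y^\circ$. Take a coordinate ball $B_r$ centered at $y_0$, and $\eta>0$ so small that $\delta\chi_\psi\ge\eta\ddb|y|^2$. Then $v'=v-\eta|y|^2$ satisfies
\[
\chi_{v'}^m\ge(1-\delta)^me^{u_1}\mu\ge e^{v'-C\delta}\mu
\]
in the viscosity sense, with $C$ independent of $\delta$. Let $S'=\max(C\delta,S-\eta r^2)$. Then $v'-S'$ is a subsolution lying below $u_2$ on $\partial B_r$. Comparison at $y_0$ gives $S\le S'$, so $S\le C\delta$. Now let $\delta\to0$.
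\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.weak}]
Part (i) is contained in Proposition \ref{C0}. For (ii), define bounded functions on $Y^\circ$ by
\[
u^*(y)=\limsup_{t\to\infty,\ f(x)\to y}\varphi(x,t),\qquad
u_*(y)=\liminf_{t\to\infty,\ f(x)\to y}\varphi(x,t).
\]
Suppose that $q$ touches $u^*$ from above at $y_0$. We may assume that the contact is strict. Choose times $t_j\to\infty$ along which the upper limit at $y_0$ is realized. Since the fibers are compact,
\[
\varphi-\ve\rho-f^*q-(t-t_j)^2
\]
has local maxima $(x_j,s_j)$ with $f(x_j)\to y_0$, $s_j-t_j\to0$ and $\varphi(x_j,s_j)\to u^*(y_0)$. At these points $\partial_t\varphi\to0$ and
\[
0<\omega\le\chi_q+\ve(\omega_{SF}-\chi).
\]
It follows that $\chi_q(y_0)\ge0$. By \eqref{ma} and \eqref{base}, $e^{u^*}\mu\le\chi_q^m$ at $y_0$. So $u^*$ is a subsolution.

If $q$ touches $u_*$ from below and $\chi_q>0$, the same argument at local minima gives $\omega\ge\chi_q+\ve(\omega_{SF}-\chi)>0$. So $u_*$ is a supersolution.

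By Lemma \ref{comparison}, $u^*\le u_*$. Hence $u:=u^*=u_*$ is a continuous solution, and $\varphi\to f^*u$ locally uniformly on $X^\circ$. The same lemma gives uniqueness. Since $\varphi$ is bounded, it also converges in $L^1(X)$.
\end{proof}

\section{Local second-order estimates near fibers}\label{sect:C2}

Fix a coordinate ball $\mathcal B\subset\subset Y'$ and a smooth trivialization $f^{-1}(\mathcal B)\cong\mathcal B\times M$, valid up to the boundary. We write points as $(y,z)$. Fix a Riemannian metric $g_M$ on $M$, and let $|\cdot|$ denote the measure $dy\,dvol_M$. All times below are large. Put
\[
\phi=\varphi-u-\ve\rho,\qquad\hat\omega=\omega_\infty+\ve(\omega_{SF}-\chi).
\]
Then $\omega=\hat\omega+\ddb\phi$, and $\hat\omega$ is uniformly equivalent to $g_\ve=|dy|^2+\ve g_M$. We know that $\phi\to0$ uniformly and that $\partial_t^2\phi\le C$. Equation \eqref{ma} reads $\cN(\phi)=0$, where
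\[
\cN(\psi)=\log\frac{(\hat\omega+\ddb\psi)^n}{\ve^ke^u\Omega}-\psi-\partial_t\psi.
\]
Let $q=q(y,t)$ be a function on the base for which $\omega_\infty+\ddb q$ stays in a compact set of positive forms. By \eqref{limit} and \eqref{base},
\begin{equation}\label{Nbase}
\cN(q)=\cN_0(q)+O(\ve),\qquad
\cN_0(q):=\log\frac{(\omega_\infty+\ddb q)^m}{\omega_\infty^m}-q-\partial_tq.
\end{equation}

Fix $y_0$ in a smaller concentric ball and a time $t_0$, and put $\ve_0=e^{-t_0}$. We write
\[
T_r(y)=f^{-1}(B_r(y)),\qquad Q_r=T_r(y_0)\times(t_0-r^2,t_0+r^2).
\]
Consider real polynomials $P=P_2(y-y_0)+c(t-t_0)$ with $\deg P_2\le2$, and let $\|P\|$ be the largest modulus of a coefficient. Fix $\sigma>0$ so small that $\|P\|\le\sigma$ implies $\omega_\infty+\ddb P\ge\omega_\infty/2$. We call $P$ \emph{admissible} if $\|P\|\le\sigma$ and $\cN_0(P)(y_0,t_0)=0$.

For admissible $P$, the metric $\omega_P=\hat\omega+\ddb P$ is uniformly equivalent to $g_\ve$. The difference $w=\phi-P$ satisfies
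\begin{equation}\label{diff}
\log\frac{(\omega_P+\ddb w)^n}{\omega_P^n}=\partial_tw+w-\cN(P),\qquad
|\cN(P)|\le Cr\ \text{ on }Q_r\ \text{ if }r\ge\sqrt{\ve_0}.
\end{equation}

The first step is an oscillation estimate at a fixed time, with constants that do not degenerate as the fibers shrink.

\begin{lem}\label{harnack}
There are $\theta,\delta_0\in(0,\frac1{100}]$ and $\Lambda\ge10$ with the following property. Let $\omega'=\omega_P(t)$ with $P$ admissible, and let $\delta\le\delta_0$ and $r\ge\Lambda\sqrt\ve$. Suppose that $w$ is smooth on a tube $T_r=T_r(y_1)$ over $\mathcal B$, that $\omega'+\ddb w>0$, and that
\[
\osc_{T_r}w\le\delta r^2,\qquad\Big|\log\frac{(\omega'+\ddb w)^n}{\omega'^n}\Big|\le\theta\delta.
\]
Then $\osc_{T_{r/8}}w\le(1-\theta)\delta r^2$.
\end{lem}

\begin{proof}
Take $y_1=0$ and normalize so that $0\le w\le\delta r^2$. We may assume that $w<\delta r^2/100$ somewhere in $T_{r/8}$, since otherwise we are done.

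\emph{Step 1.} We claim that
\begin{equation}\label{measure}
|\{w\le\delta r^2/2\}\cap T_{r/2}|\ge cr^{2m}.
\end{equation}
Fix an embedding $\iota:M\to\mathbb R^d$ with $\sum|\iota_i|\le1$. For $a\in\overline{B_{r/8}}$ and $\xi\in[-1,1]^d$, put
\[
q=-\delta|y-a|^2+\delta\ve\,\xi\cdot\iota(z).
\]
The minimum of $w-q$ on $\overline{T_{r/2}}$ is at most $(\frac1{100}+\frac1{16})\delta r^2+\delta\ve$. On the boundary, $w-q\ge\frac9{64}\delta r^2-\delta\ve$. So every minimum point is interior, and $w\le\delta r^2/2$ there.

We have $|\ddb q|_{\omega'}\le C\delta$. At a minimum point, let $\lambda_i\ge0$ be the eigenvalues of $\ddb(w-q)$ with respect to $\omega'$. The equation gives $\prod(1-C\delta+\lambda_i)\le e^\delta$, so $\sum\lambda_i\le C\delta$ if $\delta_0$ is small. The real Hessian of $w-q$ is nonnegative at this critical point, and its trace is a fixed multiple of $\sum\lambda_i$. Hence
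\begin{equation}\label{hess}
0\le D^2(w-q)\le C\delta g_\ve.
\end{equation}

Cover $M$ by finitely many compact sets, near each of which some $2k$ components of $\iota$ form a coordinate system $z$. For one of these sets, the parameters $(a,\xi)$ having a minimum point over it form a set of measure at least $cr^{2m}$. Write $\xi\cdot\iota=\xi'\cdot z+\xi''\cdot\iota''$. By Fubini's theorem, we can fix $\xi''$ so that the corresponding set of $(a,\xi')$ has measure at least $cr^{2m}$.

Put $G=w+\delta|y|^2-\delta\ve\,\xi''\cdot\iota''$. The map
\[
(y,z)\longmapsto\Big(\frac{\nabla_yG}{2\delta},\frac{\nabla_zG}{\delta\ve}\Big)
\]
sends a minimum point to its parameter $(a,\xi')$. By \eqref{hess}, its Jacobian at such a point is at most $C\delta^{2n}\ve^{2k}/(\delta^{2m}(\delta\ve)^{2k})=C$. The area formula proves \eqref{measure}.

\emph{Step 2.} By concavity of $\log\det$, the function $v=\delta r^2-w\ge0$ satisfies $\Delta_{\omega'}v\le\theta\delta$. Divide the base into cubes of side $\sqrt\ve$. By \eqref{measure}, at least $cr^{2m}\ve^{-m}$ of the cubes meeting $B_{r/2}$ have the property that $v\ge\delta r^2/2$ on a definite fraction of the tube over the cube.

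After dilating the base by $\ve^{-1/2}$, the tube over a tripled cube becomes a fixed connected domain. On it, $\ve\Delta_{\omega'}$ is uniformly elliptic with bounded coefficients. The Krylov-Safonov weak Harnack inequality gives $v\ge c\delta r^2-C\theta\delta\ve$ over each of the chosen cubes. Thus, for large $\Lambda$,
\[
\underline v(y):=\min_{X_y}v\ge c\delta r^2
\]
on a subset of $B_{3r/4}$ of measure at least $cr^{2m}$.

Suppose that $q(y)$ touches $\underline v$ from below. Then $\Delta_{\omega'}f^*q\le\theta\delta$ at some point of the fiber. Now $\Delta_{\omega'}f^*q=a^{i\bar j}q_{i\bar j}$ with $C^{-1}\le(a^{i\bar j})\le C$, because $\omega'$ is equivalent to $g_\ve$. So $\underline v$ is a viscosity supersolution of a Pucci inequality $\mathcal M^-(D^2\underline v)\le\theta\delta$ with fixed ellipticity constants. The weak Harnack inequality on the base \cite[Theorem 4.8]{CC} gives
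\[
\inf_{B_{r/8}}\underline v\ge(c-C\theta)\delta r^2\ge\theta\delta r^2
\]
for small $\theta$. This proves the lemma.
\end{proof}

\begin{lem}\label{improve}
There are $\lambda,r_0\in(0,1)$ and $\Lambda_1,C_1\ge1$, independent of $(y_0,t_0)$, with the following property. Suppose that $\Lambda_1\sqrt{\ve_0}\le r\le r_0$, and that $P$ is admissible with
\[
\|P\|\le\sigma/2,\qquad\sup_{Q_r}|\phi-P|\le r^{5/2}.
\]
Then there is an admissible $P'$ with
\[
\|P'-P\|\le C_1r^{1/2},\qquad\sup_{Q_{\lambda r}}|\phi-P'|\le(\lambda r)^{5/2}.
\]
\end{lem}

\begin{proof}
The constants $\lambda$ and $C_1$ will be fixed below. If no $r_0$ and $\Lambda_1$ work, there is a sequence of counterexamples with $r\to0$ and $\ve_0/r^2\to0$. We omit the index of the sequence, and assume that $y_0$ and the coefficients of $P$ converge.

Put $w=\phi-P$. Since $\partial_t^2w\le C$, Taylor's inequality with time steps $\pm r^2/2$ gives
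\begin{equation}\label{time}
|\partial_tw|\le Cr^{1/2}\quad\text{on }Q_{r/2}.
\end{equation}
So the left side of \eqref{diff} is $O(r^{1/2})$ on $Q_{r/2}$. For $y\in B_{r/4}(y_0)$, apply Lemma \ref{harnack} successively with
\[
r_i=8^{-i}r/4,\qquad\delta_i=C(64(1-\theta))^ir^{1/2},
\]
where $C$ is large. For each fixed $i$, the conditions $\delta_i\le\delta_0$ and $r_i\ge\Lambda\sqrt\ve$ hold far enough along the sequence. Thus
\[
\osc_{T_{r_i}(y)}w\le C(1-\theta)^ir^{5/2}.
\]
Together with \eqref{time}, this shows that a subsequence of the functions
\[
r^{-5/2}w(y_0+ry,z,t_0+r^2s),\qquad|y|<\tfrac14,\quad|s|<\tfrac1{16},
\]
converges uniformly to a continuous function $\tilde w(y,s)$. It is independent of $z$, and $|\tilde w|\le1$.

Let $(a^{i\bar j})$ be the inverse of the limit of $(\omega_\infty+\ddb P)(y_0)$. Suppose that a smooth $q(y,s)$ touches $\tilde w$ strictly from above. Then, after adding a constant of size $o(r^{5/2})$,
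\[
\tilde q=P+r^{5/2}q\Big(\frac{y-y_0}r,\frac{t-t_0}{r^2}\Big)
\]
touches $\phi$ from above at a nearby point. At that point \eqref{Nbase} gives
\[
0\le\cN(\tilde q)=r^{1/2}\big(a^{i\bar j}q_{i\bar j}-\partial_sq\big)+o(r^{1/2}).
\]
The same argument applies from below. Hence $\partial_s\tilde w=a^{i\bar j}\tilde w_{i\bar j}$ in the viscosity sense, and so classically.

Let $\tilde P$ be the parabolic Taylor polynomial of $\tilde w$ of degree two at the origin. Its coefficients are bounded by a uniform constant $C_2$. Moreover, $|\tilde w-\tilde P|\le C_2\lambda^3$ for $|y|\le\lambda$, $|s|\le\lambda^2$ and $\lambda\le1/8$. Fix $\lambda$ so that $C_2\lambda^3\le\lambda^{5/2}/2$, and put $C_1=2C_2$. Define
\[
P'=P+r^{5/2}\tilde P\Big(\frac{y-y_0}r,\frac{t-t_0}{r^2}\Big)+c'(t-t_0),
\]
where $c'$ is determined by $\cN_0(P')(y_0,t_0)=0$. Since $\tilde P$ solves the linear equation, $c'=o(r^{1/2})$. So $P'$ satisfies the conclusion far enough along the sequence, a contradiction.
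\end{proof}

At the scale of the fibers we use the small perturbation theorem of Savin \cite{Sa} and its parabolic version by Y.~Wang \cite{Wa}.

\begin{thm}[\cite{Sa,Wa}]\label{savin}
Let $F_j(D^2v,v,x,s)$ be continuous operators on a fixed cylinder, nondecreasing in $D^2v$. Assume that, in a fixed neighborhood of $(D^2v,v)=(0,0)$, they are uniformly elliptic and bounded in $C^\infty$, uniformly in $j$. Assume also that $F_j(0,0,\cdot)\to0$ uniformly. If $v_j\to0$ uniformly and $\partial_sv_j=F_j$ in the viscosity sense, then on each compact subset $v_j$ is eventually smooth and tends to $0$ in $C^\infty$. The same holds for elliptic equations.
\end{thm}

The references assume $F_j(0,0,\cdot)=0$. One reduces to that case by subtracting a small smooth solution, which the implicit function theorem provides on small cylinders or balls. Derivatives of order higher than two are controlled by Schauder estimates. We apply the theorem to $\max(\log\det,-C)$ with $C$ large, where $\log\det=-\infty$ off the positive cone.

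Let $\nabla_z$ be the Levi-Civita connection of $g_M$, and define
\[
\cD\psi=\big(\psi,\ \partial_t\psi,\ \nabla_y\psi,\ \nabla_y^2\psi,\
\ve_0^{-1/2}\nabla_y\nabla_z\psi,\ \ve_0^{-1}\nabla_z\psi,\ \ve_0^{-1}\nabla_z^2\psi\big).
\]

\begin{prop}\label{C2}
As $t_0\to\infty$, $\cD\phi\to0$ uniformly for $|t-t_0|\le1$, over compact subsets of $\mathcal B$.
\end{prop}

\begin{proof}
It suffices to estimate $\cD\phi$ on $X_{y_0}$ at time $t_0$, uniformly in $y_0$. We may assume that $\lambda\Lambda_1\ge1$. Fix a small $r_1\le r_0$. By Theorem \ref{thm.weak}, the hypothesis of Lemma \ref{improve} holds with $r=r_1$ and $P=0$ when $t_0$ is large.

Iterate the lemma until the radius first drops below $\Lambda_1\sqrt{\ve_0}$. At every step,
\[
\|P\|\le C_1\sum_i(\lambda^ir_1)^{1/2}\le Cr_1^{1/2}\le\sigma/2.
\]
We end with an admissible $P$ such that $|\phi-P|\le C\ve_0^{5/4}$ on $Q_{\sqrt{\ve_0}}$.

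Now use holomorphic charts of $X$ in which $f$ is a projection, and put
\[
y=y_0+\sqrt{\ve_0}\,y',\qquad t=t_0+\ve_0s,\qquad v=(\phi-P)/\ve_0.
\]
In these coordinates the metrics $\tilde\omega=\omega_P/\ve_0$ are uniformly positive and bounded in $C^\infty$. By \eqref{diff},
\[
\partial_sv=\log\frac{(\tilde\omega+\ddb v)^n}{\tilde\omega^n}-\ve_0v+\cN(P).
\]
The last term is bounded in $C^\infty$ and has size $O(\sqrt{\ve_0})$. Also $|v|\le C\ve_0^{1/4}$. By Theorem \ref{savin}, $v\to0$ smoothly near $y'=0$, $s=0$.

The change from these charts to the product coordinates $(y',z)$ is bounded in $C^\infty$. Scaling back gives $\cD(\phi-P)\to0$ on $X_{y_0}\times\{t_0\}$. Hence $|\cD\phi|\le Cr_1^{1/2}+o(1)$ there. Since $r_1$ is arbitrary, the proof is complete.
\end{proof}

\section{Higher-order estimates near fibers and proof of Theorem \ref{thm.smooth}}\label{sect:Ck}

Fix $y_0\in Y'$. Choose base coordinates in which $\omega_\infty(y_0)$ is Euclidean, and take $M=X_{y_0}$. Let $\Delta_M$ be the Chern Laplacian of $\omega_{SF}|_M$, and put
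\[
L=\sum_i\partial_{y^i}\partial_{\bar y^i}+\ve_0^{-1}\Delta_M-\partial_t-1.
\]
Below, $H^l$ is the ordinary Sobolev norm in all the variables $(y,z,t)$, with no dependence on $\ve_0$.

\begin{lem}\label{linear}
For even $l\ge0$ and $\psi\in C_c^\infty(\mathbb C^m\times M\times\mathbb R)$, we have $\|\cD\psi\|_{H^l}\le C_l\|L\psi\|_{H^l}$. The constant is independent of $\ve_0\in(0,1]$.
\end{lem}

\begin{proof}
By Gauduchon's theorem \cite{Ga}, there is a smooth positive measure on $M$ for which $\int\Delta_Mh=0$ for all $h$. With this measure, every complex-valued $h$ satisfies
\[
\operatorname{Re}\int(-\Delta_Mh)\bar h\ge c\int|\nabla h|^2,\qquad
\Big|\int(\Delta_Mh)\bar h\Big|\le C\int|\nabla h|^2.
\]
The first inequality follows from $\int\Delta_M|h|^2=0$. For the second, subtract the mean of $h$, integrate by parts and use the Poincar\'e inequality. Thus the numerical range of $-\Delta_M$ lies in a sector of half-angle less than $\pi/2$.

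For $\operatorname{Re}\zeta>0$, put $F=(\zeta-\ve_0^{-1}\Delta_M)h$. Pairing with $h$ gives $|\zeta|\|h\|_{L^2}\le C\|F\|_{L^2}$, and hence also $\ve_0^{-1}\|\Delta_Mh\|_{L^2}\le C\|F\|_{L^2}$. Apply this to $\Delta_M^{l/2}h$ as well. The kernel of $\Delta_M$ consists of the constants, so elliptic estimates on $M$ give
\[
|\zeta|\,\|h\|_{H^j(M)}+\ve_0^{-1}\|\nabla h\|_{H^{j+1}(M)}\le C\|F\|_{H^j(M)},\qquad j=0,l.
\]
By interpolation, $|\zeta|^{1/2}\ve_0^{-1/2}\|\nabla h\|_{H^j(M)}$ obeys the same bound.

The Fourier transform in $(y,t)$ turns $-L$ into $\zeta-\ve_0^{-1}\Delta_M$, with $\zeta=1+|\xi|^2/4+\sqrt{-1}\tau$. Use the case $j=l$ as it stands, and the case $j=0$ with the weight $(1+|\xi|^2+\tau^2)^{l/2}$. Plancherel's theorem gives the result.
\end{proof}

We next write the flow in terms of $\cD\phi$. Let $H_i$ be the lift of $\partial/\partial y^i$ that is $\omega_{SF}$-orthogonal to the fibers, and let $E_a$ be a local vertical $(1,0)$-frame. Denote by $A(\psi)$ the matrix of $\ddb\psi$ in the frame $(H_i,\ve_0^{-1/2}E_a)$. We have
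\[
\partial\bar\partial\psi(\xi,\bar\eta)=\xi\bar\eta\psi-[\xi,\bar\eta]^{0,1}\psi.
\]
The fields $H_i-\partial/\partial y^i$, and all brackets of the $H_i$, $E_a$ and their conjugates, are vertical. Therefore $A(\psi)$ is linear in $\cD\psi$, with coefficients that are smooth in $(y,z,\sqrt{\ve_0})$ up to $\ve_0=0$. Its horizontal block is $\psi_{i\bar j}+O(\sqrt{\ve_0}\,\cD\psi)$, and its vertical block is $\ve_0^{-1}\ddb(\psi|_{X_y})$.

In the same frame, $\hat\omega$ is block diagonal, with blocks $\omega_\infty+O(\ve)$ and $e^{t_0-t}\omega_{SF}|_{X_y}$. It follows that $\cN(\phi)=0$ takes the form
\begin{equation}\label{nonlin}
L\phi=\cE(y,z,t-t_0,\sqrt{\ve_0},\cD\phi).
\end{equation}
Here $\cE$ is a fixed smooth function, defined for small values of its last argument. Its derivative in that argument vanishes at $(y_0,z,0,0,0)$ for every $z$.

\begin{prop}\label{Ck}
For every even $l\ge2$ there is $r_1>0$ such that $\cD\phi$ is bounded in $H^l(U_{r_1/2})$ as $t_0\to\infty$. Here $U_r=B_r(y_0)\times M\times(t_0-r,t_0+r)$.
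\end{prop}

\begin{proof}
Write $\|\cdot\|_{l,r}$ for the norm in $H^l(U_r)$. Let $r_1/2\le r\le r_1$, and expand the derivatives of $\cE$ of order at most $l$ by the chain rule. There are three kinds of terms.

The term that is linear in the $l$-th derivatives of $\cD\phi$ has a coefficient of size $O(r_1)+o(1)$, by Proposition \ref{C2}. Products of two or more derivatives of $\cD\phi$, of total order $l$, are bounded in $L^2$ by $C\|\cD\phi\|_{L^\infty}\|\cD\phi\|_{l,r}$, by the Gagliardo-Nirenberg inequalities. All other terms are bounded by $C(1+\|\cD\phi\|_{l-1,r})$. The last two constants may depend on $r_1$.

Choose first $r_1$ small and then $t_0$ large. With $C_l$ as in Lemma \ref{linear}, we obtain
\[
C_l\|\cE\|_{l,r}\le\tfrac14\|\cD\phi\|_{l,r}+C(1+\|\cD\phi\|_{l-1,r}),\qquad
\|\cE\|_{l-1,r}\le C(1+\|\cD\phi\|_{l-1,r}).
\]
For $r<r'\le r_1$, take a cut-off function $\eta(y,t)$ that equals $1$ on $U_r$ and is supported in $U_{r'}$. Since $\eta$ comes from the base, it commutes with $\ve_0^{-1}\Delta_M$. So the commutator $[L,\eta]\phi$ involves only $\phi$ and $\nabla_y\phi$, with no negative power of $\ve_0$. Lemma \ref{linear} and \eqref{nonlin} give
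\[
\|\cD\phi\|_{l,r}\le\tfrac14\|\cD\phi\|_{l,r'}
+\frac C{(r'-r)^{l+2}}\big(1+\|\cD\phi\|_{l-1,r'}+\|\nabla_y\phi\|_{l,r'}+\|\phi\|_{l,r'}\big).
\]
We have $\|\phi\|_{l,r'}\le C\|\cD\phi\|_{l-1,r'}$. Moreover, for all small $\kappa>0$, interpolation gives
\[
\|\nabla_y\phi\|_{l,r'}\le\kappa\|\cD\phi\|_{l,r'}+C\kappa^{-1}\|\phi\|_{l,r'},\qquad
\|\cD\phi\|_{l-1,r'}\le\kappa\|\cD\phi\|_{l,r'}+C\kappa^{1-l}.
\]
Apply these in turn, with $\kappa$ a small multiple of a suitable power of $r'-r$. We find that $\Phi(r)=\|\cD\phi\|_{l,r}$ satisfies
\[
\Phi(r)\le\tfrac12\Phi(r')+C(r'-r)^{-N_l},\qquad r_1/2\le r<r'\le r_1.
\]
Since $\Phi$ is finite, the iteration lemma \cite[Chapter V, Lemma 3.1]{Gia} bounds $\Phi(r_1/2)$ in terms of $C$, $N_l$ and $r_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.smooth}]
By Propositions \ref{C2} and \ref{Ck} and interpolation, for every $l$ we have $\cD\phi\to0$ in $C^l$ near $X_{y_0}\times\{t_0\}$. Hence $\phi$, $A(\phi)$ and $A(\partial_t\phi)=\partial_tA(\phi)$ tend to zero in $C^l$ there.

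Since $\omega=\hat\omega+\ddb\phi$, this proves (i). The vertical block of $A(\phi)$ gives (ii). Finally, $\omega^n=\ve^ke^{u+\phi+\partial_t\phi}\Omega$, so
\[
Ric(\omega)+\omega_\infty=-\ddb(\phi+\partial_t\phi).
\]
This and $tr_\omega\omega_\infty\to m$ give (iii). A finite covering makes the convergence uniform on compact sets.
\end{proof}

\section{Regularity of the limit, and proofs of Theorem \ref{thm.reg} and Corollary \ref{cor}}\label{sect:reg}

On a coordinate ball $B=B_1\subset\subset Y^\circ$, add a potential of $\chi$ to $u$. We obtain a continuous plurisubharmonic function $U$ with
\[
\det U_{i\bar j}=\gamma:=e^{U+\beta_0},\qquad\beta_0\in C^\infty.
\]

\begin{lem}\label{taylor}
If $U=P+o(|y-y_0|^2)$ for a quadratic polynomial $P$, then $y_0\in Y'$.
\end{lem}

\begin{proof}
Testing with $P\pm\delta|y-y_0|^2$ shows that $P_{i\bar j}>0$ and $\det P_{i\bar j}=\gamma(y_0)$. The functions $v_r(y)=r^{-2}(U-P)(y_0+ry)$ tend to zero uniformly, and they solve
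\[
\log\det\big(P_{i\bar j}+(v_r)_{i\bar j}\big)=r^2v_r+(P+\beta_0)(y_0+ry).
\]
Theorem \ref{savin} shows that $v_r$ is smooth near $0$ for small $r$.
\end{proof}

\begin{prop}\label{generic}
The set $Y^\circ\setminus Y'$ has measure zero.
\end{prop}

\begin{proof}
Suppose that $B\setminus Y'$ has positive measure. By \cite{K98}, there is a plurisubharmonic $v\in C(\overline B)$ with
\[
\det v_{i\bar j}=\gamma1_{Y'}\ \text{ in }B,\qquad v=U\ \text{ on }\partial B.
\]
By the comparison principle $v\ge U$, and $v\ne U$ since their measures differ. Write $\max(v-U)=4a>0$.

Let $\sigma_\delta$ be a standard mollifier, and put $\psi=v*\sigma_\delta+a(|y|^2-1)$ on $B'=B_{1-\delta}$. Concavity of $\det^{1/m}$ gives (see \cite{BT})
\begin{equation}\label{moll}
(\det\psi_{i\bar j})^{1/m}\ge(\gamma^{1/m}1_{Y'})*\sigma_\delta+a.
\end{equation}
For small $\delta$, we have $U-\psi\le-2a$ somewhere in $B'$, and $U-\psi\ge-a$ on $\partial B'$. Let $\Gamma$ be the compact set of points at which $U-\psi$ has a supporting affine function on $\overline{B'}$ of slope at most $a/4$. Every such slope occurs, and only at interior points.

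\emph{Step 1. We have $|\Gamma|\ge c$, independently of $\delta$.} Replace $U$ by an inf-convolution $U^\tau$. This is a semiconcave supersolution of $\det\le C$. At almost every point of its contact set, $D^2(U^\tau-\psi)\ge0$, and hence
\[
\det\nolimits_{\mathbb R}D^2(U^\tau-\psi)\le C\big(\det(U^\tau-\psi)_{i\bar j}\big)^2
\le C\big(\det U^\tau_{i\bar j}\big)^2\le C.
\]
The gradient is Lipschitz on the contact set, so the area formula bounds the measure of this set below by $c$. As $\tau\to0$, the contact sets eventually lie in any given neighborhood of $\Gamma$. Thus $|\Gamma|\ge c$.

\emph{Step 2. Almost every point of $\Gamma$ lies in $Y'$.} Let $E$ be the convex envelope of $U-\psi$. By Alexandrov's theorem, it suffices to consider a density point $y_0$ of $\Gamma$ at which $E$ is twice differentiable. Let $P$ be the second-order Taylor polynomial of $\psi+E$ at $y_0$. Then $U\ge P-o(r^2)$ on $B_r=B_r(y_0)$, and $U\le P+o(r^2)$ on $\Gamma\cap B_r$.

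Put $S(r)=\sup_{B_r}(U-P)_+$. Since $U$ is subharmonic, the mean value inequality on balls of radius $\kappa r\le r/2$ gives
\[
S(r/2)\le\kappa^{-2m}\frac{|B_r\setminus\Gamma|}{|B_r|}S(r)+C\kappa^2r^2+o(r^2).
\]
Letting $\kappa$ tend to zero slowly with $r$, we get $S(r/2)\le o(1)S(r)+o(r^2)$. Hence $S(r)=o(r^2)$, and Lemma \ref{taylor} applies.

\emph{Step 3.} On $\Gamma\cap Y'$ we have $U_{i\bar j}\ge\psi_{i\bar j}$. By \eqref{moll},
\[
\gamma^{1/m}\ge(\gamma^{1/m}1_{Y'})*\sigma_\delta+a\quad\text{on }\Gamma\cap Y'.
\]
As $\delta\to0$, the convolution converges in measure to $\gamma^{1/m}$ on $Y'\cap B$. Hence $|\Gamma\cap Y'|\to0$. This contradicts Steps 1 and 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.reg}]
The first assertion is Proposition \ref{generic}. In case (a), equation \eqref{limit} is a semilinear Laplace equation, and its continuous solutions are smooth. In case (b), the Aubin-Yau theorem \cite{Y} gives a smooth solution on $Y$, which equals $u$ by uniqueness.

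Assume (c), and $V\neq\emptyset$. On each regular fiber, the two conditions imply $\partial\omega_0\wedge\bar\partial\omega_0=0$, and hence $\partial\bar\partial\omega_0^j=0$ for all $j$. Stokes' theorem then gives
\[
b(y)=\int_{X_y}\omega_0^k.
\]
By Lelong's lower bound for the volume of analytic sets, $b\ge c>0$. With this formula for $b$ we can follow the argument of Song-Tian \cite{ST12}.

Let $\tilde Y\to Y$ be a projective resolution that is an isomorphism over $Y^\circ$, and let $\beta$ be a K\"ahler form on $\tilde Y$. By Kodaira's lemma, there is a function $\psi\le0$ with analytic singularities exactly over $V$ and with $\chi+\ddb\psi\ge c\beta$. Write $\mu=e^F\beta^m$ and $J=\beta^m\wedge\omega_0^k/\Omega$. Up to a constant factor,
\begin{equation}\label{density}
e^{F(y)}=\int_{X_y}J^{-1}\omega_0^k\Big/\int_{X_y}\omega_0^k.
\end{equation}

We need two properties of $F$. First, $J\ge c\chi^m\wedge\omega_0^k/\Omega$, and the right side is locally comparable to a nonzero sum of squared moduli of holomorphic functions. So Jensen's inequality and $b\ge c$ give
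\[
\int e^{pF}\beta^m\le C\int_XJ^{1-p}\Omega<\infty
\]
for some $p>1$. Second, consider $J^{\pm1}$ and the $\omega_0$-horizontal lifts of coordinate vector fields of $\tilde Y$. By the \L ojasiewicz inequality, these and their derivatives are bounded by powers of $e^{-\psi}$. Differentiating the fiber integrals in \eqref{density} gives, for some $N_1$,
\[
e^{|F|}+|\nabla F|_\beta+|\nabla^2F|_\beta\le Ce^{-N_1\psi}.
\]

Let $\zeta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $F_j=\zeta(\psi+j)F$. These functions are smooth on $\tilde Y$. They have the two properties above uniformly in $j$, after increasing $N_1$. Solve
\[
\omega_j^m=e^{u_j+F_j}\beta^m,\qquad\omega_j=\chi+j^{-1}\beta+\ddb u_j>0.
\]
The uniform $L^p$ bound on $e^{F_j}$ gives $|u_j|\le C$ by \cite{EGZ09,DP}.

Consider $Q=\log tr_\beta\omega_j-A(u_j-\psi)$, which tends to $-\infty$ over $V$. The Aubin-Yau inequality and $\Delta_\beta u_j\ge-C$ give, for large $A\ge N_1$,
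\[
\Delta_{\omega_j}Q\ge tr_{\omega_j}\beta-\frac{Ce^{-N_1\psi}}{tr_\beta\omega_j}-C.
\]
At a maximum of $Q$, either $tr_\beta\omega_j\le e^{-N_1\psi}$ or $tr_{\omega_j}\beta\le C$. In the second case the equation gives $tr_\beta\omega_j\le Ce^{F_j}\le Ce^{-N_1\psi}$. In both cases $Q\le C$, so $tr_\beta\omega_j\le Ce^{-A\psi}$ on $Y^\circ$.

By the Evans-Krylov and Schauder estimates, a subsequence of $u_j$ converges smoothly on $Y^\circ$ to a bounded solution of \eqref{limit}. By Lemma \ref{comparison}, this solution is $u$. Hence $Y'=Y^\circ$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $m=1$, apply Theorem \ref{thm.reg}(a). If $m=n-1$, apply Theorem \ref{thm.reg}(c). The only other case is $n=4$, $m=2$. Then the fibers are surfaces, so $\partial\bar\partial\omega_0^2$ vanishes on them for degree reasons, and (c) holds because $\omega_0$ is pluriclosed. In every case $Y'=Y^\circ$, and Theorem \ref{thm.smooth} applies.
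\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AT} D. Angella, V. Tosatti, \emph{Leafwise flat forms on Inoue-Bombieri surfaces}, J. Funct. Anal. 285 (2023).
\bibitem{ASS} S. Armstrong, L. Silvestre, C. Smart, \emph{Partial regularity of solutions of fully nonlinear, uniformly elliptic equations}, Comm. Pure Appl. Math. 65 (2012).
\bibitem{AL} M. Avellaneda, F.-H. Lin, \emph{Compactness methods in the theory of homogenization II}, Comm. Pure Appl. Math. 42 (1989).
\bibitem{BT} E. Bedford, B. A. Taylor, \emph{The Dirichlet problem for a complex Monge-Amp\`ere equation}, Invent. Math. 37 (1976).
\bibitem{CC} L. Caffarelli, X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, AMS Colloq. Publ. 43, 1995.
\bibitem{DP} J.-P. Demailly, N. Pali, \emph{Degenerate complex Monge-Amp\`ere equations over compact K\"ahler manifolds}, Internat. J. Math. 21 (2010).
\bibitem{Ev} L. C. Evans, \emph{The perturbed test function method for viscosity solutions of nonlinear PDE}, Proc. Roy. Soc. Edinburgh Sect. A 111 (1989).
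\bibitem{EGZ08} P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{A priori $L^\infty$-estimates for degenerate complex Monge-Amp\`ere equations}, Int. Math. Res. Not. (2008).
\bibitem{EGZ09} P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Singular K\"ahler-Einstein metrics}, J. Amer. Math. Soc. 22 (2009).
\bibitem{EGZ11} P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Viscosity solutions to degenerate complex Monge-Amp\`ere equations}, Comm. Pure Appl. Math. 64 (2011).
\bibitem{FZ20} F. T.-H. Fong, Y. Zhang, \emph{Local curvature estimates of long-time solutions to the K\"ahler-Ricci flow}, Adv. Math. 375 (2020).
\bibitem{FZ15} F. T.-H. Fong, Z. Zhang, \emph{The collapsing rate of the K\"ahler-Ricci flow with regular infinite time singularity}, J. Reine Angew. Math. 703 (2015).
\bibitem{Ga} P. Gauduchon, \emph{Le th\'eor\`eme de l'excentricit\'e nulle}, C. R. Acad. Sci. Paris 285 (1977).
\bibitem{Gia} M. Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton Univ. Press, 1983.
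\bibitem{G1} M. Gill, \emph{Convergence of the parabolic complex Monge-Amp\`ere equation on compact Hermitian manifolds}, Comm. Anal. Geom. 19 (2011).
\bibitem{G2} M. Gill, \emph{The Chern-Ricci flow on smooth minimal models of general type}, preprint (2013).
\bibitem{GL} V. Guedj, C. H. Lu, \emph{Quasi-plurisubharmonic envelopes 3: Solving Monge-Amp\`ere equations on hermitian manifolds}, J. Reine Angew. Math. 800 (2023).
\bibitem{HLT} H.-J. Hein, M.-C. Lee, V. Tosatti, \emph{Collapsing immortal K\"ahler-Ricci flows}, Forum Math. Pi 13 (2025).
\bibitem{K98} S. Ko\l odziej, \emph{The complex Monge-Amp\`ere equation}, Acta Math. 180 (1998).
\bibitem{K08} S. Ko\l odziej, \emph{H\"older continuity of solutions to the complex Monge-Amp\`ere equation with the right-hand side in $L^p$: the case of compact K\"ahler manifolds}, Math. Ann. 342 (2008).
\bibitem{LTZ} M.-C. Lee, V. Tosatti, J. Zhang, \emph{Gromov-Hausdorff limits of immortal K\"ahler-Ricci flows}, arXiv:2602.19913.
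\bibitem{LT} Y. Li, V. Tosatti, \emph{Generic regularity of intermediate complex structure limits}, preprint.
\bibitem{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).
\bibitem{ST07} J. Song, G. Tian, \emph{The K\"ahler-Ricci flow on surfaces of positive Kodaira dimension}, Invent. Math. 170 (2007).
\bibitem{ST12} J. Song, G. Tian, \emph{Canonical measures and K\"ahler-Ricci flow}, J. Amer. Math. Soc. 25 (2012).
\bibitem{ST16} J. Song, G. Tian, \emph{Bounding scalar curvature for global solutions of the K\"ahler-Ricci flow}, Amer. J. Math. 138 (2016).
\bibitem{Su1} H. Sun, \emph{Gromov-Hausdorff limits of the Chern-Ricci flow on smooth Hermitian minimal models of general type}, arXiv:2604.04710.
\bibitem{Su2} H. Sun, \emph{Convergence of the Chern-Ricci flow on complex minimal surfaces of general type}, arXiv:2605.22347.
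\bibitem{TW10} V. Tosatti, B. Weinkove, \emph{The complex Monge-Amp\`ere equation on compact Hermitian manifolds}, J. Amer. Math. Soc. 23 (2010).
\bibitem{TW15} V. Tosatti, B. Weinkove, \emph{On the evolution of a Hermitian metric by its Chern-Ricci form}, J. Differential Geom. 99 (2015).
\bibitem{TWY15} V. Tosatti, B. Weinkove, X. Yang, \emph{Collapsing of the Chern-Ricci flow on elliptic surfaces}, Math. Ann. 362 (2015).
\bibitem{TWY18} V. Tosatti, B. Weinkove, X. Yang, \emph{The K\"ahler-Ricci flow, Ricci-flat metrics and collapsing limits}, Amer. J. Math. 140 (2018).
\bibitem{Wa} Y. Wang, \emph{Small perturbation solutions for parabolic equations}, Indiana Univ. Math. J. 62 (2013).
\bibitem{Y} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).
\end{thebibliography}

\end{document}
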